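\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{property}[theorem]{Property}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\hd}{\hat{d}}

\title{Compact routing with optimal stretch through nearby helpers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $G$ be a weighted undirected graph on $n$ vertices and let $k\ge3$ be an integer. We show how the source of a message can find a nearby vertex whose table either provides a route to the destination or gives a strong lower bound on the distance to it. This leads to the following labeled routing schemes. In all of them the routing is deterministic, no handshake is used, labels and headers have polylogarithmic size, and the space does not depend on the normalized diameter.
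\begin{itemize}
\item Schemes of stretch $5$ with $\Ot(n^{1/3})$ space at each vertex, and of stretch $7$ with $\Ot(n^{1/4})$ space at each vertex. Both stretches are optimal. Roditty and Tov [PODC'15] obtained $5+\eps$ and $9+\eps$.
\item For every $k$, a scheme of stretch $2k-1$ with $\Ot(n^{1/k})$ space per vertex on average. This is optimal under the girth conjecture. Chechik, Kadria, Lifshitz and Roditty [2026] obtained stretch about $2.47k$, or $2k-1$ in expectation.
\item For every $k$, a scheme of stretch $2k+1-\frac1{2k}$ with $\Ot(n^{1/k})$ space at each vertex. Under the girth conjecture this space is optimal for this stretch, up to polylogarithmic factors. The best previous stretch was about $3.42k$ in weighted graphs and $3.05k$ in unweighted graphs.
\end{itemize}
\end{abstract}

\section{Introduction}

Every weighted undirected graph on $n$ vertices has a \emph{spanner}~\cite{ADDJS93} and a \emph{distance oracle}~\cite{TZ05} of size $\Ot(n^{1+1/k})$ that approximate all its distances within a factor of $2k-1$. A \emph{compact routing scheme}, as introduced by Peleg and Upfal~\cite{PU89}, is the distributed counterpart of these structures. A preprocessing algorithm gives each vertex a routing table and a short label. A vertex that holds a message must then choose an outgoing edge from its own table, the label of the destination and a short header. The scheme has \emph{stretch} $s$ if every message from $u$ to $v$ travels at most $s\cdot d(u,v)$.

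Under the girth conjecture of Erd\H{o}s~\cite{Er64}, any stretch below $2k+1$ requires tables of total size $\Omega(n^{1+1/k})$~\cite{TZ01,Zi22}. The conjecture is known for $k=1,2,3,5$. Thus $2k-1$ is the best stretch one can hope for with tables of size $\Ot(n^{1/k})$, even if only the average size is bounded. Thorup and Zwick~\cite{TZ01} attained it when the source and the destination first perform a handshake. Without a handshake their stretch is $4k-5$. Whether routing can match the tradeoff of distance oracles has remained open for every $k\ge3$.

Chechik~\cite{Ch13} was the first to lower the coefficient of $k$, to about $3.68$. Roditty and Tov~\cite{RT15} came close to the optimum for $k=3$. Their stretch is $5+\eps$, and $4k-7+\eps$ in general, with tables of size $\Ot(\frac1\eps n^{1/k}\log D)$, where $D$ is the ratio of the largest to the smallest distance. Kadria and Roditty~\cite{KR25} obtained stretch about $2.64k$ with a bound on the average table size. Very recently, Chechik, Kadria, Lifshitz and Roditty~\cite{CKLR26} reduced this to about $2.47k$, and to $2k-1$ in expectation if the source may flip coins. With a bound on every table their stretch is about $3.05k$ in unweighted graphs and $3.42k$ in weighted graphs. In expectation these become about $2.67k$ (with an additive term) and $3.07k$.

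In this paper we obtain stretch exactly $2k-1$, for every message, with tables of average size $\Ot(n^{1/k})$. For $k=3$ and $k=4$ we obtain it with this bound on every table. For $k\ge5$ and a bound on every table we do not reach $2k-1$. Our stretch there is $2k+1-\frac1{2k}$, which exceeds it by less than $2$. Since this stretch is below $2k+1$, the lower bound above applies to it and the table size is tight up to polylogarithmic factors. Table~\ref{T-1} lists the old and the new bounds.

\begin{table}[t]
\centering\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|c|c|c|}
\hline
Reference & Graph & Stretch & Table size\\
\hline\hline
Thorup and Zwick~\cite{TZ01} & Weighted & $4k-5$ & $\Ot(n^{1/k})$\\ \hline
Roditty and Tov~\cite{RT15} & Weighted & $4k-7+\eps$ & $\Ot(\frac1\eps n^{1/k}\log D)$\\ \hline
Chechik et al.~\cite{CKLR26} & Weighted & $\approx(1+\eps)3.42k+O(1)$ & $\Ot(\frac1\eps n^{1/k}\log D)$\\ \hline
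Chechik et al.~\cite{CKLR26} & Unweighted & $\approx3.05k+1$ & $\Ot(n^{1/k})$\\ \hline
Chechik et al.~\cite{CKLR26} & Weighted & $\approx2.47k-1.47$ & $\Ot(n^{1/k})$ on average\\ \hline
Chechik et al.~\cite{CKLR26} & Weighted & $2k-1$ in expectation & $\Ot(n^{1/k})$ on average\\
\hline\hline
{\bf Theorem~\ref{T-5}} & Weighted & $5$ & $\Ot(n^{1/3})$\\ \hline
{\bf Theorem~\ref{T-7}} & Weighted & $7$ & $\Ot(n^{1/4})$\\ \hline
{\bf Theorem~\ref{T-avg}} & Weighted & $2k-1$ & $\Ot(n^{1/k})$ on average\\ \hline
{\bf Theorem~\ref{T-worst}} & Weighted & $2k+1-\frac1{2k}$ & $\Ot(n^{1/k})$\\ \hline
\end{tabular}
\caption{Labeled routing without a handshake. Sizes hold at every vertex unless stated otherwise.}\label{T-1}
\end{table}

To explain the main idea, let $q=n^{1/k}$, let $A_0,\dots,A_{k-1}$ be the landmark sets of Thorup and Zwick, and let $h_i(x)=d(x,A_i)$. Consider a message from $u$ to $v$, and put $\Delta=d(u,v)$. The source knows about $q$ closest vertices of each $A_i$. If the vertex $p$ of $A_i$ closest to $v$ is not among them, then $h_{i+1}(v)\le h_i(v)+2\Delta$. This growth of $2\Delta$ per level is what gives stretch $4k$. The schemes of~\cite{Ch13,KR25,CKLR26} send the message on a visit to a landmark of the source, and turn an unsuccessful visit into a lower bound on $\Delta$. A visit at level $i$ may cost $\Theta(i\Delta)$.

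Our messages also make visits, but only to vertices within distance about $\Delta$ of the source. As in~\cite{RT15}, we color the vertices with $q$ colors, and each vertex stores routes to landmarks of its own color. A vertex $w$ with the color of $p$ can then be responsible for a ball containing $q^2$ vertices of $A_i$. If it does not know $p$, then
\[
h_{i+2}(w)-d(u,w)\le \Delta+h_i(v).
\]
This says little about $v$ if $w$ is simply a closest vertex of the right color. Instead, we let $u$ keep the $\Ot(q)$ vertices that \emph{maximize the left-hand side}. Either $v$ is one of them, and is reached directly, or all of them score at least as well as $v$ does. In the second case $h_{i+2}(v)\le h_i(v)+2\Delta$. The growth is now $\Delta$ per level, as in the distance oracle.

Our first technique makes this choice of helpers precise. The second, a variant of a technique of Roditty and Tov, carries the message from a helper to a landmark. Its routes are only approximately shortest, but we show that whenever this could hurt the final bound, another part of the route is shorter by a larger amount.

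Section~\ref{S-prelim} fixes notation and collects standard tools. Section~\ref{S-tech} develops the two techniques. Section~\ref{S-small} applies them to stretches $5$ and $7$, and Section~\ref{S-general} treats general $k$.

\section{Preliminaries}\label{S-prelim}

The graph $G=(V,E)$ is connected and has positive real edge weights. We work in the fixed port model. Headers may be rewritten, and a route may visit a vertex more than once. Sizes are counted in words, where a word holds $O(\log n)$ bits or one distance value. Ties between vertices are always broken by their names.

We assume that $n$ is large and that $3\le k\le\log_2n$, since for larger $k$ we may use the schemes for $\lfloor\log_2 n\rfloor$. The factors hidden by $\Ot(\cdot)$ are polynomial in $k$ and $\log n$, and hence polylogarithmic in $n$. For a sufficiently large constant $\alpha$, put
\[
q=n^{1/k},\qquad \tilde q=\lceil\alpha q\log n\rceil,\qquad \theta=\frac1{32k^2},\qquad \eta=\frac{\theta}{3k}.
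\]

The \emph{vicinity} $B(x)$ consists of the $\tilde q$ vertices closest to $x$, and $\rho(x)$ is the largest distance from $x$ to one of them. Note that $\rho(y)\le d(y,x)+\rho(x)$. We need the following extension of the standard property of vicinities~\cite{ABLP90}, which is the case $f=0$.

\begin{property}\label{P-list}
Let $f:V\to\mathbb R$ and $\kappa>0$. Let $\Lambda(x)$ consist of the $\tilde q$ vertices $w$ with the largest score $f(w)-\kappa d(x,w)$. If $w\in\Lambda(x)$ and $y$ lies on a shortest path from $x$ to $w$, then $w\in\Lambda(y)$.
\end{property}
\begin{proof}
Moving from $x$ to $y$ raises the score of $w$ by $\kappa d(x,y)$, and raises no score by more. So every vertex that precedes $w$ at $y$ also precedes it at $x$.
\end{proof}

\begin{lemma}[Tree routing~\cite{TZ01,FG01}]\label{L-tree}
The vertices of a tree can be given tables and labels of $O(\log^2n)$ bits so that a message carrying the label of its destination is routed to it, from any vertex, along the tree path.
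\end{lemma}

The next lemma is the coloring method of Abraham et al.~\cite{AGMNT08}, with weights added.

\begin{lemma}[Coloring]\label{L-color}
Suppose that we are given polynomially many sets of $\tilde q$ vertices and polynomially many weight functions $\mu:V\to[0,1]$. There is a coloring $c$ of $V$ with $\lceil q\rceil$ colors such that each set contains every color and, for each $\mu$, every color class has weight $O(\mu(V)/q+\log n)$.
\end{lemma}
\begin{proof}
Color the vertices uniformly and independently. A given set misses a given color with probability $n^{-\Omega(\alpha)}$, and the weights are bounded by Chernoff's inequality. A union bound completes the proof.
\end{proof}

For sets $A_i\subseteq V$ of \emph{landmarks}, let $p_i(x)$ be the vertex of $A_i$ closest to $x$ and let $h_i(x)=d(x,p_i(x))$. We put $h_k(x)=\infty$. The following lemma combines constructions of Thorup and Zwick~\cite{TZ05,TZ01}. The sets need not be nested.

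\begin{lemma}[Landmarks]\label{L-land}
There are nonempty sets $A_0=V,A_1,\dots,A_{k-1}$ such that every $x\in V$ satisfies $h_1(x)\le\rho(x)$ and
\begin{enumerate}
\item $|\{y\in A_i: d(x,y)<h_{i+1}(x)\}|=O(q\log n)$ for $0\le i\le k-1$;
\item $|\{y\in A_i: d(x,y)<h_{i+2}(x)\}|=O(q^2\log n)$ for $0\le i\le k-2$;
\item $|\{y\in A_i: d(x,y)<h_{i+1}(y)\}|=O(q\log n)$ for $i=0,1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Given $Y\subseteq V$ and an integer $s\ge1$, we first build a set $F(Y,s)$ of size $O(s\log n)$ such that each $x$ has at most $2|Y|/s$ vertices $y\in Y$ with $d(x,y)<d(y,F(Y,s))$. Start from the empty set. Let $W$ be the set of vertices $x$ that violate the bound, and add $s$ independent uniform samples from $W$. For each $y$, the expected number of vertices of $W$ that are closer to $y$ than all the samples is at most $|W|/s$. So for some outcome at most half of $W$ still violates the bound. Repeat $O(\log n)$ times.

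For $1\le i\le k-1$, form $A_i$ by keeping each vertex of $A_{i-1}$ independently with probability $1/q$. For $i=1,2$ also add $F(A_{i-1},\lceil n/q^i\rceil)$ to $A_i$. With high probability $|A_i|=O(nq^{-i}\log n)$. This gives item~3 and the last case of each of items~1 and~2. The sets $A_{i+1}$ and $A_{i+2}$ contain random samples of $A_i$ of rates $1/q$ and $1/q^2$. With high probability they therefore meet the $\tilde q$, respectively $O(q^2\log n)$, vertices of $A_i$ closest to $x$, whenever $A_i$ is that large. This gives the other claims. Finally, add one fixed vertex to all the sets to make them nonempty.
\end{proof}

A nonempty set of vertices is \emph{closed towards $y$} if it contains every shortest path from each of its members to $y$. Such a set is spanned by a shortest path tree rooted at $y$. We maintain a family $\T$ of trees. It contains a minimum spanning tree of $G$, and a shortest path tree rooted at $y$ for each nonempty set of the following kinds:
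\begin{itemize}
\item the \emph{vicinity tree} of $y\in V$, on $\{x: y\in B(x)\}$;
\item the level-$i$ \emph{cluster tree} of $y\in A_i$, on $\{x: d(x,y)<h_{i+1}(x)\}$;
\item the level-$i$ \emph{cell tree} of $y\in A_i$, on $\{x: p_i(x)=y\}$;
\item for $i=0,1$, the level-$i$ \emph{ball tree} of $y\in A_i$, on $\{x: d(x,y)<h_{i+1}(y)\}$.
\end{itemize}
These sets are closed towards $y$ by Property~\ref{P-list} and the triangle inequality. By Lemma~\ref{L-land} each vertex lies in $\Ot(q)$ of the trees. For every tree that contains it, a vertex stores the name of the tree, its own table and label from Lemma~\ref{L-tree}, the name and label of the root, and its distance from the root.

Let $P$ be a shortest path and let $y\in P$. An \emph{advance} from $y$ along $P$ moves to the last vertex of $P$ that lies in $B(y)$, using the vicinity tree of that vertex, and then crosses the next edge of $P$ if there is one. Its length equals that of the part of $P$ that it replaces. It either reaches the end of $P$ or has length at least $\rho(y)$.

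\section{Two routing techniques}\label{S-tech}

This section contains two lemmas. The first lets a source find helpers near it, and the second lets a helper route to distant landmarks.

For the analysis we divide the ordered pairs of distinct vertices into three types. Fix a shortest path from $u$ to $v$ and let $\Delta=d(u,v)$. A vertex $x$ of this path is \emph{crowded} if $\rho(x)\le\theta\Delta$. The pair has \emph{type I} if no vertex of the path is crowded, \emph{type II} if some crowded $x$ has $d(x,v)\ge\Delta/8$, and \emph{type III} otherwise. For a pair of type III,
\begin{equation}\label{E-III}
h_1(v)\le\rho(v)\le\Delta/8+\theta\Delta\le\Delta/4 .
\end{equation}
The routing algorithms know neither $\Delta$ nor the type.

\begin{lemma}[Helpers]\label{L-helper}
We can give each vertex $\Ot(1)$ lists of $\tilde q$ vertices, and add trees to $\T$ so that each vertex still lies in $\Ot(q)$ trees, with the following result. Let $0\le i\le k-3$ and $\gamma\in\{0,1,\frac12,\dots,\frac1k\}$. Let $u\ne v$, $\Delta=d(u,v)$ and $b=h_{i+2}(v)$, and assume that $b\le2k\Delta$. Given $i,\gamma,b$ and the name of $v$, the vertex $u$ locally obtains one of three outcomes:
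\begin{enumerate}
\item[(a)] a tree of $\T$ that leads from $u$ to $v$ along a shortest path;
\item[(b)] the conclusion that $\Delta>b/2$;
\item[(c)] one of its lists, $\Lambda$, such that every $w\in\Lambda$ is joined to $u$ by a shortest path in a tree of $\T$ rooted at $w$, and $r=d(u,w)$ satisfies $r\le(1+\theta)\Delta$ and
\begin{equation}\label{E-score}
h_{i+2}(w)-(1+\gamma)r\ \ge\ b-(1+\gamma)\Delta+\xi .
\end{equation}
Here $\xi=\gamma\Delta/16$ if $(u,v)$ has type II, and $\xi=0$ otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
$\;$\\
{\bf Preprocessing:} Fix $i$ and $\gamma$, and write $h=h_{i+2}$. For every integer power $H$ of $1+\eta$ define
\[
\sigma_x(w)=\min\{h(w),H\}-(1+\gamma)d(x,w),\qquad R=\{x: H/5\le h(x)\le2H\}.
\]
Let $\Lambda(x)$ consist of the $\tilde q$ vertices with the largest score $\sigma_x$. Call $w$ \emph{usable} for $x$ if $w\in\Lambda(x)$ and all shortest paths from $x$ to $w$ lie in $R$. By Property~\ref{P-list}, the set of vertices for which $w$ is usable is empty or closed towards $w$. In the second case we add its shortest path tree to $\T$. Every $x\in R$ stores $H$ and $\Lambda(x)$, and marks the usable members.

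A vertex lies in $R$ for $O(1/\eta)$ values of $H$, and for each of them it joins at most $\tilde q$ trees. There are $O(k^2)$ choices of $i$ and $\gamma$, so the space bounds hold.

{\bf Routing:} If $b=0$ the outcome is (b). Otherwise consider the power $H$ with $b\le H<(1+\eta)b$. If $v$ is usable for $u$, the outcome is (a). If $u\in R$, $v\notin\Lambda(u)$ and all members of $\Lambda(u)$ are usable for $u$, the outcome is (c) with $\Lambda=\Lambda(u)$. In all other cases it is (b).

We have $\sigma_u(v)=b-(1+\gamma)\Delta$. Consider any $w$ with $\sigma_u(w)\ge\sigma_u(v)$, and let $r=d(u,w)$. Since $\sigma_u(w)\le H-(1+\gamma)r$,
\[
r\le\Delta+H-b\le\Delta+2k\eta\Delta\le(1+\theta)\Delta .
\]
Suppose that $\Delta\le b/2$, and let $x$ be on a shortest path from $u$ to such a $w$. Then
\begin{align*}
h(x)&\le h(u)+r\le(b+\Delta)+(\Delta+H-b)\le2H,\\
2h(x)&\ge h(u)+h(w)-r\ge(b-\Delta)+\sigma_u(v)\ge2b-3\Delta\ge b/2 .
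\end{align*}
As $b/4\ge H/5$, we get $x\in R$. This applies to $w=v$ and, if $v\notin\Lambda(u)$, to every member of $\Lambda(u)$. Hence the outcome is (a) or (c) whenever $\Delta\le b/2$, so conclusion (b) is correct.

In outcome (c) every member of $\Lambda$ scores at least $\sigma_u(v)$. This proves the bound on $r$, and \eqref{E-score} when $\xi=0$. It remains to treat type II with $\gamma\ge1/k$. Let $x$ be crowded, with $d(x,v)\ge\Delta/8$. Every $z\in B(x)$ has
\begin{align*}
\sigma_u(z)&\ge\bigl(b-d(x,v)-\theta\Delta\bigr)-(1+\gamma)\bigl(\Delta-d(x,v)+\theta\Delta\bigr)\\
&\ge\sigma_u(v)+\gamma\Delta/8-3\theta\Delta\ \ge\ \sigma_u(v)+\gamma\Delta/16 .
\end{align*}
There are $\tilde q$ such vertices $z$, so every member of $\Lambda$ has at least this score.
\end{proof}

The family $\T$ is now complete. A \emph{hop} is an edge of $G$ or a path in a tree of $\T$. It is specified by a port number, or by the name of a tree and a label in it. A \emph{program} is a walk made of at most $\beta=\lceil\alpha\eta^{-1}\log(n/\eta)\rceil$ hops. It has a description of size $\Ot(1)$, and a message that carries this description can follow it. Let $d_\beta(x,y)$ be the length of a shortest program from $x$ to $y$, and put
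\[
\hd(x,y)=\min\{d_\beta(x,y),\,(1+\eta)d(x,y)\}.
\]
For $0\le i\le k-2$, we say that $x$ \emph{sees} $p\in A_i$ \emph{at level $i$} if $\hd(x,p)<h_{i+2}(x)$. Since $\hd\ge d$, a vertex sees $O(q^2\log n)$ landmarks at each level. At level $k-2$ it sees all of them.

The next lemma follows the relay method of Roditty and Tov~\cite[Lemma~8]{RT15}. Here a relay knows only the landmarks that it sees, and we avoid the factor $\log D$ by the standard use of a minimum spanning tree for very short distances.

\begin{lemma}[Relays]\label{L-relay}
Fix a level $i\le k-2$, a landmark $p\in A_i$, and a set $Z\subseteq V$ that meets every vicinity. Each vertex that sees $p$ can be assigned a \emph{record} of size $\Ot(1)$ with the following property. If all vertices of $Z$ that see $p$ store their records, then any vertex $x$ that stores its record can route to $p$ along a walk of length at most $\hd(x,p)$, with a header of size $\Ot(1)$.
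\end{lemma}
\begin{proof}
$\;$\\
{\bf Preprocessing:} Let $\lambda(x)$ be the least total length of a sequence of programs that leads from $x$ to $p$, in which every program but the last ends at a vertex of $Z$ that sees $p$. The record of $x$ contains $d(x,p)$ and, if $x\ne p$, the first nonempty program of an optimal sequence.

{\bf Routing:} The message follows the program in the record of $x$. If this ends at $z\ne p$, it continues with the record of $z$, and so on. Each program reduces $\lambda$ by its own length, so the walk has length $\lambda(x)$.

Clearly $\lambda(x)\le d_\beta(x,p)$. Write $h=h_{i+2}$ and $\ell=d(x,p)>0$. It suffices to show that $(1+\eta)\ell<h(x)$ implies $\lambda(x)\le(1+\eta)\ell$. Let $s_0=\eta\ell/(4n^2)$. We construct a sequence of programs, the first starting at $x$, such that the start $z$ of each satisfies
\begin{equation}\label{E-inv}
d(z,p)\le\ell\qquad\text{and}\qquad(1+\eta)d(z,p)<h(z).
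\end{equation}

Let $P$ be a shortest path from $z$ to $p$. The program first goes, in the minimum spanning tree, to the last vertex of $P$ within distance $s_0$ of $z$. Each edge of this tree path has weight at most $s_0$, so the hop has length at most $ns_0$. Unless it is at $p$, the program then crosses the next edge of $P$. From here on, at a vertex $y\in P$ with $s=d(z,y)$, it acts as follows:
\begin{itemize}
\item If $y=p$, it ends.
\item Otherwise, if $\rho(y)\le\eta s/8$, it hops to some $z'\in Z\cap B(y)$ in the vicinity tree of $z'$ and ends.
\item Otherwise it advances along $P$.
\end{itemize}
An advance that does not reach $p$ multiplies $s$ by more than $1+\eta/8$. Since $s_0<s\le\ell$, the number of hops is $O(\eta^{-1}\log(n/\eta))$, which is at most $\beta$.

If the program ends by the second rule, then
\[
d(z',p)\le d(z,p)-(1-\eta/8)s,\qquad h(z')\ge h(z)-(1+\eta/8)s .
\]
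As $(1+\eta)(1-\eta/8)\ge1+\eta/8$, the vertex $z'$ satisfies \eqref{E-inv}. In particular it sees $p$, and the next program may start there. The distance to $p$ strictly decreases, so there are at most $n$ programs. Since $1+\eta/8\le(1+\eta/2)(1-\eta/8)$, each has length at most $ns_0$ plus $1+\eta/2$ times the decrease that it achieves. Therefore $\lambda(x)\le n^2s_0+(1+\eta/2)\ell\le(1+\eta)\ell$.
\end{proof}

We apply Lemma~\ref{L-color} to all vicinities, to all lists of Lemma~\ref{L-helper}, and to the indicator functions of the sets of landmarks seen by each vertex at each level. None of these depends on the coloring. Each vertex stores the colors of the vertices in its vicinity and its lists. For every landmark $p$ we use Lemma~\ref{L-relay} with a color class $Z(p)$, whose members we call the \emph{servers} of $p$. There are two useful choices.
\begin{itemize}
\item \emph{Balanced servers:} $Z(p)$ is the class of the color $c(p)$. Every vertex stores $\Ot(q)$ records.
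\item \emph{Common servers:} $Z(p)$ is a smallest color class, the same one for all $p$. At most $n/q$ vertices store records, and each of them stores $\Ot(q^2)$.
\end{itemize}

\section{Applications to small stretch}\label{S-small}

We first describe the steps shared by all our schemes. We do so for general $k$, and then derive stretches $5$ and $7$.

\paragraph{The common steps.}
The tables hold everything described so far. Write $b_i=h_i(v)$. For $0\le i\le k-1$, the label of $v$ contains $p_i(v)$, its color, $b_i$, and the label of $v$ in the level-$i$ cell tree of $p_i(v)$. Thus a message that reaches $p_i(v)$ is delivered at a further cost of $b_i$. Note that $p_0(v)=v$.

Let $u\ne v$ be the source and let $\Delta=d(u,v)$. If $u$ is in the vicinity tree of $v$, or in its level-$0$ cluster or ball tree, the message takes a shortest path. Otherwise $\rho(u)\le\Delta$ and $b_1\le\Delta$. Next, if $u$ is in the level-$1$ cluster or ball tree of $p_1(v)$, the message goes through $p_1(v)$ at a cost of at most $\Delta+2b_1\le3\Delta$. From now on we assume that none of these cases applies. Then $h_2(p_1(v))\le d(u,p_1(v))\le\Delta+b_1$, and so
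\begin{equation}\label{E-start}
\rho(u)\le\Delta,\qquad b_1\le\Delta,\qquad b_2\le\Delta+2b_1 .
\end{equation}
Let $i^*$ be the least $i$ such that $u$ is in the level-$i$ cluster tree of $p_i(v)$. We have $2\le i^*\le k-1$. As in~\cite{TZ01}, for $i<i^*$,
\begin{equation}\label{E-TZ}
b_{i+1}\le\Delta+h_{i+1}(u)\le\Delta+d(u,p_i(v))\le b_i+2\Delta .
\end{equation}
In particular $b_i\le2i\Delta$ for $i\le i^*$.

Each scheme has a top level $t\in\{k-2,k-1\}$. The source computes
\[
\tau=\min\{i^*,t\},\qquad J=\{i: 0\le i\le\tau-2,\ i\equiv t \pmod 2\},\qquad g_i=\frac{b_{i+2}-b_i}2\quad(i\in J).
\]
Note that $|J|\le t/2$. We call $g_i$ the \emph{gap} of level $i$, and write $a^+=\max\{a,0\}$.

\begin{lemma}\label{L-growth}
For $j\in J$ we have $b_j\le j\Delta+2\sum_{i\in J,\,i<j}(g_i-\Delta)$. Moreover,
\[
b_\tau\le t\Delta+2\sum_{i\in J}(g_i-\Delta),
\]
and for a pair of type III, $b_\tau\le(t-\frac12)\Delta+2\sum_{i\in J}(g_i-\Delta)^+$.
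\end{lemma}
\begin{proof}
Sum the gaps, starting from $b_0=0$ if $t$ is even and from $b_1\le\Delta$ if $t$ is odd. This gives the first bound, and the second when $\tau\equiv t\pmod 2$. Otherwise the sum ends at $b_{\tau-1}$, and we use $b_\tau\le b_{\tau-1}+2\Delta$ from \eqref{E-TZ}, together with $\tau+1\le t$.

For type III we have $b_1\le\Delta/4$ by \eqref{E-III}. If $t$ is odd, this saves $3\Delta/4$ at the start of the sum. If $t$ is even, then $0\in J$, and \eqref{E-start} gives $2(g_0-\Delta)=b_2-2\Delta\le-\Delta/2$.
\end{proof}

Put $e=0$ for a pair of type I, and $e=\theta\Delta$ for the other types. Let $w$ be $u$ itself, or a vertex joined to $u$ by a shortest path in a tree of $\T$, with $r=d(u,w)\le(1+\theta)\Delta$. For every $j\le\tau$,
\begin{equation}\label{E-hat}
\hd(w,p_j(v))\le d(w,p_j(v))+\theta\Delta\qquad\text{and}\qquad\hd(w,p_j(v))\le r+\Delta+b_j+e .
\end{equation}
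Indeed, $d(w,p_j(v))\le r+\Delta+b_j\le3k\Delta$ and $3k\eta=\theta$. This proves the first bound, and the second for types II and III. For type I, hop from $w$ to $u$, advance along the fixed shortest path to $v$, and hop to $p_j(v)$ in its cell tree. No vertex of the path is crowded, so $1/\theta$ advances suffice. This is a program of length exactly $r+\Delta+b_j$.

To \emph{probe} a level $i\in J$ with parameter $\gamma$, the source applies Lemma~\ref{L-helper}. In outcome (a) it delivers the message along a shortest path. In outcome (b) the probe is \emph{void}: the message does not move, and $g_i\le b_{i+2}/2<\Delta$. In outcome (c) the message goes to a server $w\in\Lambda$ of $p_i(v)$, which we call the \emph{helper}. It carries $r=d(u,w)$ and the tree label of $u$, so it can return at cost $r$. The probe \emph{succeeds} if $w$ sees $p_i(v)$ at level $i$, that is, if $w$ holds the record. Otherwise it \emph{fails}.

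If any $w\in\Lambda$ does not see $p_i(v)$ at level $i$, then $h_{i+2}(w)\le r+\Delta+b_i+e$ by \eqref{E-hat}. Together with \eqref{E-score} this gives the main inequality:
\begin{equation}\label{E-fail}
2(g_i-\Delta)\le\gamma(\Delta-r)+e-\xi .
\end{equation}

Now let $t=k-2$, and suppose that the message has moved from $u$ to a server $w$ of $p_\tau(v)$ that lies in $B(u)$ or in $\Lambda$. It can \emph{finish from $w$} as follows. If $\tau=i^*$, it returns to $u$ and takes the cluster tree of $p_\tau(v)$. Otherwise $\tau=k-2$, so $w$ sees $p_\tau(v)$ and uses its record. In both cases, by \eqref{E-hat}, the whole walk from $u$ to $v$ has length at most
\[
\Phi(w)=2d(u,w)+\Delta+2b_\tau+e .
\]

\begin{lemma}\label{L-finish}
Let $t=k-2$. Then $\Phi(w)\le(2k-1)\Delta$ in each of the following cases.
\begin{enumerate}
\item $w\in B(u)$, and $g_i\le\Delta$ for every $i\in J$.
\item $i\in J$ has the largest gap, $w$ is in the list returned by Lemma~\ref{L-helper} for $i$ and $\gamma=1/|J|$, and $w$ does not see $p_i(v)$ at level $i$.
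\end{enumerate}
\end{lemma}
\begin{proof}
Let $r=d(u,w)$, and note that $2k-1=2t+3$.

In the first case $r\le\rho(u)\le\Delta$, and $b_\tau\le t\Delta$ by Lemma~\ref{L-growth}. This settles type I, where $e=0$. For type II, a crowded vertex within distance $7\Delta/8$ of $u$ gives $r\le\rho(u)\le(7/8+\theta)\Delta$. For type III we have $b_\tau\le(t-\frac12)\Delta$. Either saving exceeds $e=\theta\Delta$.

In the second case let $m=|J|$, so that $\gamma m=1$ and $2m+1\le k$. Lemma~\ref{L-growth} and \eqref{E-fail} give
\[
2b_\tau\le2t\Delta+4m(g_i-\Delta)\le2t\Delta+2(\Delta-r)+2m(e-\xi).
\]
The terms in $r$ cancel in $\Phi(w)$, which is the reason for the choice of $\gamma$. We get
\[
\Phi(w)\le(2t+3)\Delta+(2m+1)e-2m\xi .
\]
For type I, $e=\xi=0$. For type II, $(2m+1)e\le k\theta\Delta<\Delta/8=2m\xi$. For type III we use the last bound of Lemma~\ref{L-growth} instead. It gives $2b_\tau\le(2t-1)\Delta+2(\Delta-r)^++2me$, and hence
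\[
\Phi(w)\le2\max\{r,\Delta\}+2t\Delta+(2m+1)e\le\bigl(2t+2+(k+2)\theta\bigr)\Delta\le(2t+3)\Delta .\qedhere
\]
\end{proof}

\paragraph{Stretch $5$.}
For $k=3$ no probe is needed. The route has the same shape as in the $(5+\eps)$-stretch scheme of~\cite{RT15}. The gain comes from Lemmas~\ref{L-relay} and~\ref{L-finish}.

\begin{theorem}\label{T-5}
Every weighted undirected graph has a routing scheme of stretch $5$ with $\Ot(n^{1/3})$ space at each vertex, and labels and headers of size $\Ot(1)$.
\end{theorem}
\begin{proof}
Take $k=3$, $t=1$ and balanced servers. Then $\tau=1$ and $J=\emptyset$. After the common steps, the message goes to a server $w\in B(u)$ of $p_1(v)$ and finishes from $w$. The first case of Lemma~\ref{L-finish} applies.
\end{proof}

\paragraph{Stretch $7$.}
For $k=4$ there is one level to probe. The difficulty is that the probe asks for a helper of color $c(v)$, whereas finishing asks for one of color $c(p_2(v))$, and we cannot afford to visit both.

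\begin{theorem}\label{T-7}
Every weighted undirected graph has a routing scheme of stretch $7$ with $\Ot(n^{1/4})$ space at each vertex, and labels and headers of size $\Ot(1)$.
\end{theorem}
\begin{proof}
$\;$\\
{\bf Preprocessing:} Take $k=4$, $t=2$ and balanced servers. For $w\in V$ and $p\in A_2$, let $N_w(p)$ be the number of vertices $v$ with $p_2(v)=p$ that $w$ sees at level $0$. Then $\sum_pN_w(p)=O(q^2\log n)$. Call $p$ \emph{heavy} for $w$ if $N_w(p)>q$, and \emph{light} otherwise.

In the application of Lemma~\ref{L-color} we include two more weight functions for each $w$. One is the indicator of the heavy landmarks. The other is $N_w(p)/q$ on the light landmarks and zero elsewhere. Both have total weight $O(q\log n)$. So each color has $O(\log n)$ landmarks that are heavy for $w$, and $N_w$ sums to $O(q\log n)$ over the light landmarks of each color. We add the following to the tables.
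\begin{itemize}
\item Each $w$ stores its level-$0$ record for every $v$ that it sees at level $0$ and for which $p_2(v)$ is light for $w$ and has color $c(w)$.
\item For each member $w$ of each of its lists, $u$ stores the landmarks of color $c(w)$ that are heavy for $w$, together with $u$'s own level-$2$ records for them.
\end{itemize}
Both additions have size $\Ot(q)$.

{\bf Routing:} After the common steps we have $\tau=2$ and $J=\{0\}$. Let $p=p_2(v)$. The source applies Lemma~\ref{L-helper} with $i=0$ and $\gamma=1$. In outcome (a) the message takes a shortest path. In outcome (b) we have $g_0<\Delta$, and the message finishes from a server of $p$ in $B(u)$. The first case of Lemma~\ref{L-finish} applies to it.

In outcome (c), let $w_0$ be a member of $\Lambda$ of color $c(p)$. If $p$ is light for $w_0$, put $w=w_0$. Otherwise let $w$ be a member of $\Lambda$ of color $c(v)$. The message goes to $w$. With either choice, $w$ holds a level-$0$ record for $v$ exactly when it sees $v$ at level $0$. If it does, it uses the record, and by \eqref{E-hat} the total length is at most $2d(u,w)+\Delta+e\le4\Delta$.

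Suppose that $w$ does not see $v$. If $p$ is light for $w_0$, then $w$ is a server of $p$ and the message finishes from $w$. If $p$ is heavy for $w_0$, the message returns to $u$, which holds a record for $p$. The total length is then at most $2d(u,w)+\hd(u,p)+b_2\le\Phi(w)$, by \eqref{E-hat}. In both cases the second case of Lemma~\ref{L-finish} bounds the length by $7\Delta$.
\end{proof}

\section{Routing schemes for general $k$}\label{S-general}

For larger $k$, a successful probe at level $j$ does not end the search, since $b_j$ may be much larger than $j\Delta$. We therefore continue to lower levels. Each further success lowers the level by at least two, which pays for the additional probe.

The \emph{descent} starts when the first probe of a message succeeds. Let $w$ and $j$ be the helper and the level of the latest successful probe. The header keeps track of both.
\begin{enumerate}
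\item The helper computes $L=d(w,p_j(v))-d(u,w)-b_j$. By the triangle inequality $L\le\Delta$. If $b_j\le(j+\frac34)L$, the message goes from $w$ to $p_j(v)$ and then to $v$.
\item Otherwise it returns to $u$. Among the levels of $J$ below $j$, the source probes one with the largest gap, using $\gamma=0$. If this probe succeeds, step~1 is repeated with the new helper and level.
\item If the probe fails or is void, or if $J$ has no level below $j$, the message goes back through $u$ to $w$, then to $p_j(v)$, and then to $v$.
\end{enumerate}

\begin{lemma}\label{L-descent}
If the first probe succeeds and is followed by the descent, then the message reaches $v$ along a walk of total length at most $(2t+3-\frac1{2k})\Delta$.
\end{lemma}
\begin{proof}
Let $s\ge1$ be the number of successful probes, and let $w$, $j$ and $L$ belong to the last of them. Then $0\le j\le t-2s$, so $2s+2j\le2t-2$. A trip from $u$ to a helper and back costs at most $2(1+\theta)\Delta$. If a probe in step~2 delivers the message, the total is at most $(2s(1+\theta)+1)\Delta\le(2t+1)\Delta$.

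In all other cases the walk ends with a part $u\to w\to p_j(v)\to v$. By the first bound in \eqref{E-hat}, this part has length at most
\[
d(u,w)+d(w,p_j(v))+\theta\Delta+b_j\le(2+3\theta)\Delta+L+2b_j .
\]
If the descent ends in step~1, this part is preceded by $s-1$ trips, and $b_j\le(j+\frac34)\Delta$. The total is at most $(2s+2j+\frac52+(2s+1)\theta)\Delta\le(2t+1)\Delta$.

If it ends in step~3, the part is preceded by at most $s+1$ trips. Every gap below level $j$ is at most $(1+\theta/2)\Delta$: after a failure this follows from \eqref{E-fail} with $\gamma=0$, and after a void probe the gaps are less than $\Delta$. Lemma~\ref{L-growth} gives $b_j\le j(1+\theta/2)\Delta$. The test in step~1 was negative and $j+\frac34\le k$, so
\begin{equation}\label{E-L}
L<\frac{b_j}{j+3/4}\le\Bigl(1-\frac3{4k}+\frac\theta2\Bigr)\Delta .
\end{equation}
The total length divided by $\Delta$ is therefore at most
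\[
2s+2j+5-\frac3{4k}+\Bigl(2s+j+\frac{11}2\Bigr)\theta\ \le\ 2t+3-\frac3{4k}+3k\theta\ \le\ 2t+3-\frac1{2k}.\qedhere
\]
\end{proof}

\paragraph{Stretch $2k-1$.}
With common servers, the helper of a failed probe is also a server of $p_\tau(v)$. The move to it is then the first step of the final route, and nothing is wasted.

\begin{theorem}\label{T-avg}
For every integer $k\ge3$, every weighted undirected graph has a routing scheme of stretch $2k-1$ with tables of total size $\Ot(n^{1+1/k})$, and labels and headers of size $\Ot(1)$. All but at most $n^{1-1/k}$ tables have size $\Ot(n^{1/k})$, and the remaining ones have size $\Ot(n^{2/k})$.
\end{theorem}
\begin{proof}
$\;$\\
{\bf Preprocessing:} Take $t=k-2$ and common servers. Trees and lists use $\Ot(q)$ space at every vertex. Records use $\Ot(q^2)$ space at each of at most $n/q$ vertices.

{\bf Routing:} After the common steps, if $J\ne\emptyset$, the source probes a level with the largest gap, using $\gamma=1/|J|$. Unless this delivers the message along a shortest path, there are three possibilities.
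\begin{itemize}
\item The set $J$ is empty or the probe is void. Then no gap exceeds $\Delta$. The message finishes from a server in $B(u)$, and the first case of Lemma~\ref{L-finish} applies.
\item The probe fails at a helper $w$. The message finishes from $w$, and the second case of Lemma~\ref{L-finish} applies.
\item The probe succeeds. The message performs the descent, and Lemma~\ref{L-descent} applies.
\end{itemize}
In each of them the length is at most $(2t+3)\Delta=(2k-1)\Delta$.
\end{proof}

\paragraph{Stretch $2k+1-\frac1{2k}$.}
Finally, we bound every table. The helper of a failed probe may now have the wrong color for finishing, so the message returns to the source.

\begin{theorem}\label{T-worst}
For every integer $k\ge3$, every weighted undirected graph has a routing scheme of stretch $2k+1-\frac1{2k}$ with $\Ot(n^{1/k})$ space at each vertex, and labels and headers of size $\Ot(1)$.
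\end{theorem}
\begin{proof}
$\;$\\
{\bf Preprocessing:} Take $t=k-1$ and balanced servers. Every table has size $\Ot(q)$.

{\bf Routing:} After the common steps we have $\tau=i^*$. So $u$ is in the level-$\tau$ cluster tree of $p_\tau(v)$, and it can compute $L=d(u,p_\tau(v))-b_\tau\le\Delta$. The \emph{default route} $u\to p_\tau(v)\to v$ has length $L+2b_\tau$. If $b_\tau\le(t+\frac34)L$, the message takes it, at a cost of at most $(2t+\frac52)\Delta=(2k+\frac12)\Delta$.

Otherwise, if $J\ne\emptyset$, the source probes a level with the largest gap, using $\gamma=0$. If the probe delivers the message we are done. If it succeeds, the message performs the descent, and Lemma~\ref{L-descent} gives the claim because $2t+3=2k+1$.

If the probe fails or is void, or if $J=\emptyset$, the message takes the default route from $u$. As in the proof of Lemma~\ref{L-descent}, all gaps are at most $(1+\theta/2)\Delta$, so $b_\tau\le t(1+\theta/2)\Delta$. As in \eqref{E-L}, it follows that $L<b_\tau/(t+\frac34)\le(1-\frac3{4k}+\frac\theta2)\Delta$. The total length is at most
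\[
2(1+\theta)\Delta+L+2b_\tau\le\Bigl(2t+3-\frac3{4k}+\bigl(t+\tfrac52\bigr)\theta\Bigr)\Delta\le\Bigl(2k+1-\frac1{2k}\Bigr)\Delta .\qedhere
\]
\end{proof}

Whether stretch $2k-1$ is possible for $k\ge5$ with $\Ot(n^{1/k})$ space at every vertex remains open.

\begin{thebibliography}{99}

\bibitem{AGMNT08}
I.~Abraham, C.~Gavoille, D.~Malkhi, N.~Nisan and M.~Thorup.
Compact name-independent routing with minimum stretch.
\emph{ACM Trans. Algorithms}, 4(3), 2008.

\bibitem{ADDJS93}
I.~Alth\"ofer, G.~Das, D.~Dobkin, D.~Joseph and J.~Soares.
On sparse spanners of weighted graphs.
\emph{Discrete Comput. Geom.}, 9, 1993.

\bibitem{ABLP90}
B.~Awerbuch, A.~Bar-Noy, N.~Linial and D.~Peleg.
Improved routing strategies with succinct tables.
\emph{J. Algorithms}, 11(3), 1990.

\bibitem{Ch13}
S.~Chechik.
Compact routing schemes with improved stretch.
In \emph{Proc. PODC}, 2013.

\bibitem{CKLR26}
S.~Chechik, A.~Kadria, G.~Lifshitz and L.~Roditty.
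Optimal (randomized) compact routing schemes.
arXiv:2611.04744, 2026.

\bibitem{Er64}
P.~Erd\H{o}s.
Extremal problems in graph theory.
In \emph{Theory of Graphs and its Applications}, 1964.

\bibitem{FG01}
P.~Fraigniaud and C.~Gavoille.
Routing in trees.
In \emph{Proc. ICALP}, 2001.

\bibitem{KR25}
A.~Kadria and L.~Roditty.
Compact routing schemes in undirected and directed graphs.
In \emph{Proc. DISC}, 2025. arXiv:2503.13753.

\bibitem{PU89}
D.~Peleg and E.~Upfal.
A trade-off between space and efficiency for routing tables.
\emph{J. ACM}, 36(3), 1989.

\bibitem{RT15}
L.~Roditty and R.~Tov.
New routing techniques and their applications.
In \emph{Proc. PODC}, 2015. arXiv:1407.6730.

\bibitem{TZ01}
M.~Thorup and U.~Zwick.
Compact routing schemes.
In \emph{Proc. SPAA}, 2001.

\bibitem{TZ05}
M.~Thorup and U.~Zwick.
Approximate distance oracles.
\emph{J. ACM}, 52(1), 2005.

\bibitem{Zi22}
A.~Zinovyev.
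Space-stretch tradeoff in routing revisited.
In \emph{Proc. DISC}, 2022.

\end{thebibliography}

\end{document}
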